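\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\theoremstyle{remark}
\newtheorem{clm}{Claim}

\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Gam}{\Gamma}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\title{The Hurwitz bound for ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every smooth compact quotient $S$ of the unit ball in $\C^2$ satisfies $|\Aut(S)| \le 288 e(S)$, and that equality holds exactly for the regular covers of one Deligne--Mostow orbifold. This orbifold is the unique complex hyperbolic $2$-orbifold of least volume. Stover proved these statements for arithmetic quotients and conjectured them in general.
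\end{abstract}


\section{Introduction}\label{sec:intro}

A compact Riemann surface of genus $g \ge 2$ has at most $84(g-1)$ automorphisms. The reason is that the $(2,3,7)$-triangle orbifold has the least area of all quotients of the disk by Fuchsian groups. In this paper we solve the corresponding problem for the ball $\B^2 \subset \C^2$.

Let $\Gam_* < \PU(2,1)$ be the Deligne--Mostow lattice with weights $(\frac{2}{12}, \frac{2}{12}, \frac{2}{12}, \frac{7}{12}, \frac{11}{12})$ \cite{DM, Mostow}. It is cocompact and arithmetic, and $e(\B^2/\Gam_*) = 1/288$, where $e$ is the orbifold Euler characteristic; see \cite{Sauter} and \cite[\S 4]{Stover}.

\begin{thm}\label{thm:Aut}
Every smooth projective surface $S$ with universal cover $\B^2$ satisfies
\[
|\Aut(S)| \le 288 e(S).
\]
Equality holds if and only if $S/\Aut(S)$ is the orbifold $\B^2/\Gam_*$.
\end{thm}

We deduce this from the following statement about lattices. Volumes refer to the metric of holomorphic curvature $-1$, for which $\mathrm{vol} = \frac{8\pi^2}{3} e$.

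\begin{thm}\label{thm:Vol}
Every lattice $\Gam < \PU(2,1)$ satisfies $e(\B^2/\Gam) \ge 1/288$, that is, $\mathrm{vol}(\B^2/\Gam) \ge \pi^2/108$. Equality holds if and only if $\Gam$ is conjugate to $\Gam_*$.
\end{thm}

Stover \cite{Stover} proved both theorems for arithmetic lattices, using Prasad's volume formula. The general statements are his Conjectures 2.3 and 1.3; the problem is recalled in \cite{LS}. Without arithmeticity, the best earlier bound known to us in the compact case is $|\Aut(S)| \le 5184 e(S)$, which Stover \cite[Prop.~2.4]{Stover} derived from work of Xiao \cite{Xiao, Xiao2}. A weaker bound, valid in all dimensions, is due to Adeboye and Wei \cite{AW}. Parker \cite{Parker} proved that every noncompact quotient of $\B^2$ of finite volume has volume at least $1/4$. Since $1/4 > \pi^2/108$, our task is to treat cocompact lattices. For real hyperbolic $3$-space, the analogue of Theorem \ref{thm:Vol} is due to Gehring, Marshall, and Martin \cite{GM, MM}.

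Call a cocompact lattice $\Gam$ \emph{small} if $e(\B^2/\Gam) \le 1/288$. The proof has three steps.
\begin{enumerate}

\item In \S\ref{sec:Index}, we use the holomorphic Lefschetz formula to show that either $\Gam$ has a nonzero automorphic form of weight $3$, $4$, or $5$, or a certain stratum $Z$ of $\B^2/\Gam$ has negative Euler characteristic. Up to finitely many points, $Z$ is the image of the mirrors of order three.

\item In \S\ref{sec:Forms}, we study the divisor of such a form when $\Gam$ is small. Its components have so little area that they can be listed, and the only possibility determines $\Gam$ up to conjugacy.

\item In \S\ref{sec:Tubes}, we estimate the volume of tubes around mirrors and show that $Z$ has nonnegative Euler characteristic when $\Gam$ is small.

\end{enumerate}
The facts about complex reflections used in the last two steps are collected in \S\ref{sec:Mirrors}, and the theorems are deduced in \S\ref{sec:End}. No computer calculations are needed.

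Several of the tools have a history. Combining Riemann--Roch formulas to force a pluricanonical section is familiar from the theory of threefolds \cite{CC}. The inflection divisor of a foliation is classical; see \cite{Pereira}. Collars around fixed sets of elliptic elements are central to \cite{GM, MM}, and tubes in complex hyperbolic space are studied in \cite{BM, HT}. Applying Knapp's theorem \cite{Knapp} to a pair of complex reflections is a standard device; see \cite{DPP}.


\section{Automorphic forms and topological invariants}\label{sec:Index}

Until \S\ref{sec:End}, $\Gam < \PU(2,1)$ is a cocompact lattice and $e = e(\B^2/\Gam)$. Choose a torsion-free normal subgroup $\Gam_0$ of finite index, and set $S = \B^2/\Gam_0$ and $G = \Gam/\Gam_0$. Let $\Omega$ and $K$ be the cotangent and canonical bundles of $S$. Both are ample, and $K^2 = 3e(S) = 3e|G|$. Put
\[
P_m = \dim H^0(S, K^m)^G, \qquad Q_m = \dim H^0(S, \Omega \otimes K^m)^G.
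\]
A \emph{form of weight $m$} is an element of $H^0(S,K^m)^G$.

The stabilizer $\Gam_p$ of a point $p \in \B^2$ acts on the tangent space as a finite subgroup of $\U(2)$. Let $Z \subset \B^2/\Gam$ be the image of the set of points $p$ for which $\det(\Gam_p)$ has order exactly $3$. We write $\chi$ for the compactly supported Euler characteristic of the underlying space of a constructible set.

\begin{prop}\label{prop:Index}
We have $\chi(Z) \le P_3 + P_4 + Q_0 + Q_1 - 1$.
\end{prop}

\begin{proof}
For a $G$-bundle $E$, write $\chi^G(E) = \sum (-1)^i \dim H^i(S,E)^G$, and set
\[
I_m = \chi^G(K^m) - \chi^G(\Omega \otimes K^m) + \chi^G(K^{m+1}).
\]
Apply the holomorphic Lefschetz formula \cite[\S 4]{AS} to $g \in G$ and the virtual bundle $\sum (-1)^i \Omega^i \otimes K^m$. On a component $F$ of the fixed set of $g$, the conormal part of $\sum (-1)^i \Omega^i$ cancels the denominator in that formula. The cotangent part combines with the Todd class to give the Euler class of $F$. Thus $F$ contributes $\chi(F)$ times the scalar by which $g$ acts on $K^m|_F$. Averaging over $G$, we find that $I_m$ is the Euler characteristic of the image in $\B^2/\Gam$ of $\{p : \det(\Gam_p)^m = 1\}$. Hence $\chi(Z) = I_3 - I_1$.

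Kodaira vanishing gives $\chi^G(K^m) = P_m$ for $m \ge 2$. Griffiths vanishing \cite[\S 7.3]{Laz} says that $K \otimes E \otimes \det E \otimes L$ has no higher cohomology when $E$ and the line bundle $L$ are ample. Taking $E = \Omega$ and $L = K$ gives $\chi^G(\Omega \otimes K^3) \ge 0$, so $I_3 \le P_3 + P_4$. On the other hand, $\chi^G(K) = P_1 - Q_0 + 1$. Also $\chi^G(\Omega \otimes K) \le Q_1$, because $H^2(S, \Omega \otimes K)$ is dual to the space of holomorphic vector fields on $S$, which is zero. Therefore $I_1 \ge 1 - Q_0 - Q_1$.
\end{proof}

We next convert the sections counted by $Q_j$ into scalar forms. Let $(z,w)$ be the coordinates on $\B^2$. For a parametrized curve $x(t)$, the Wronskian $\det(x', x'')$ is multiplied by the Jacobian under a projective transformation. It vanishes identically if and only if the curve lies in a complex line.

Given $\omega = (P\,dz + Q\,dw) \otimes (dz \wedge dw)^j$, let $\xi = Q \partial_z - P \partial_w$ and define
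\[
\mc{I}(\omega) = \det(\xi, D_\xi \xi)\, (dz \wedge dw)^{3j+2},
\]
where $D$ is the flat derivative. The determinant is the Wronskian of the integral curves of $\xi$, and $\mc{I}(h\omega) = h^3 \mc{I}(\omega)$ for a function $h$. Since $\Omega \cong T_S \otimes K$, it follows that $\mc{I}(\omega)$ is a form of weight $3j+2$ when $\omega$ is $\Gam$-invariant.

\begin{lem}\label{lem:Inflection}
If $\omega \in H^0(S, \Omega \otimes K^j)^G$ is nonzero, then $\mc{I}(\omega) \ne 0$.
\end{lem}

\begin{proof}
Otherwise $\omega$ defines a foliation whose leaves in $\B^2$ lie in complex lines. Remove the divisorial zeros, so that the foliation is given on $\B^2$ by a vector field $\xi$ with isolated zeros. A line containing a leaf is tangent to $\xi$ along all of its intersection with $\B^2$.

Suppose that $\xi(p) = 0$, and let $v$ be any direction. The function $\det(\xi, v)$ vanishes at $p$, hence at a sequence of nonsingular points tending to $p$. The lines through these points in the direction $v$ are tangent to $\xi$, and so is their limit. Thus the foliation is the pencil of lines through $p$. Then $p$ is its only singular point and is fixed by $\Gam$, which is absurd.

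So the foliation of $S$ is nonsingular. Let $N$ be its normal bundle. Then $c_2(\Omega \otimes N) = 0$, and $N^2 = 0$ by Bott's vanishing theorem \cite{Bott}. Hence $K \cdot N = -e(S)$.

Now regard $\B^2$ as the set of negative lines in $V = \C^{2,1}$. Let $\ell_x$ be the line corresponding to $x$, and let $\Pi_x$ be the plane spanned by the leaf through $x$. Then $N = \Hom(\ell, V/\Pi)$ and $K = \ell^3 \otimes (\det V)^{-1}$, so $N^3 \otimes K = (V/\Pi)^3 \otimes (\det V)^{-1}$. The hermitian form induces an invariant metric on this bundle. Its curvature is pulled back under the holomorphic map $x \mapsto \Pi_x$, which has rank at most one. Therefore $(3N + K)^2 = 0$, which gives $K \cdot N = -e(S)/2$. This is a contradiction.
\end{proof}


\section{Curves and mirrors}\label{sec:Mirrors}

Let $C \subset S$ be an irreducible curve with normalization $\wt{C}$ and stabilizer $H \le G$. The \emph{order} $n$ of $C$ is the order of the kernel of the action of $H$ on $\wt{C}$. The quotient $\wt{C}/H$ is a hyperbolic orbifold, of genus $g$ say. Write $r_p \ge 1$ for its cone order at $p$, and set
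\[
\kappa = 2g - 2 + \sum_p \Big(1 - \frac{1}{r_p}\Big) \ge \frac{1}{42}.
\]
When $g = 0$, the list of the $r_p > 1$ is the \emph{signature} of $C$. The signatures with $\kappa < 1/10$ are $(2,3,r)$ for $7 \le r \le 14$, where $\kappa = \frac16 - \frac1r$, together with $(2,4,5)$, $(2,4,6)$, and $(3,3,4)$, where $\kappa = \frac1{20}, \frac1{12}, \frac1{12}$.

Degrees of $H$-equivariant line bundles on $\wt{C}$ will always be divided by $|H|/n$. Thus $\deg K_{\wt{C}} = \kappa$, and a bundle with a nonzero invariant meromorphic section $A$ has degree
\begin{equation}\label{eq:Degree}
\deg A = \sum_{p \in \wt{C}/H} \frac{\ord_p A}{r_p}.
\end{equation}
Such a section exists whenever the kernel acts trivially on the bundle.

A \emph{line} is a complex geodesic $M = u^\perp$ in $\B^2$, where $u \in \C^{2,1}$ is a unit positive vector, called a \emph{polar vector}. For two lines put $\gamma(M,M') = |\langle u, u' \rangle|$. This equals $\cos \theta$ if they meet at angle $\theta$, and $\cosh(\delta/2)$ if they are disjoint and at distance $\delta$. If the stabilizer $\Gam_M$ is cocompact on $M$, then $M$ covers a totally geodesic curve $C$, and we attach the invariants of $C$ to $M$. In this case $K$ has degree $3\kappa/2$, so the conormal bundle has degree $\kappa/2$. A \emph{mirror} is the fixed line of a nontrivial complex reflection in $\Gam$. It covers a component of the fixed set of an element of $G$, so its stabilizer is cocompact.

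Given $p \in M$, we use ball coordinates in which $p = 0$ and $M = \{z = 0\}$, and we write $M^\perp = \{w = 0\}$. The point $(z,w)$ corresponds to $v_0 + z v_1 + w v_2$ for an orthonormal basis with $v_0$ negative. The group $\Gam_{M,p} = \Gam_M \cap \Gam_p$ has order $n r_p$ and consists of matrices $\diag(\alpha, \beta)$. The order of $M^\perp$, if it is a mirror, divides $r_p$. After rotating $w$, the line orthogonal to $M$ at a given point at distance $\delta$ from $p$ has polar vector
\begin{equation}\label{eq:Polar}
\cosh(\delta/2)\, v_2 + \sinh(\delta/2)\, v_0.
\end{equation}

\begin{lem}\label{lem:Parity}
Let $M$ be a line of order $n \ge 1$ with cocompact stabilizer. Define $c_p$ modulo $r_p$ by requiring $\alpha^n \beta^{c_p} = 1$ on $\Gam_{M,p}$. Then
\begin{equation}\label{eq:Normal}
\frac{n\kappa}{2} \equiv \sum_p \frac{c_p}{r_p} \pmod 1.
\end{equation}
If $n$ is odd and some $r_p$ is even, then the number of cone points at which $r_p$ has maximal $2$-adic valuation is even. In particular, $\kappa \ge 1/15$ when $n$ is odd.
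\end{lem}

\begin{proof}
Apply \eqref{eq:Degree} to the $n^{th}$ power of the conormal bundle, where the leading term of an invariant section is $w^{c_p}(dz)^n$. This gives \eqref{eq:Normal}. Let $l$ be the least common multiple of the $r_p$. If $n$ is odd, then $l\kappa$ is even, and if $l$ is even, then $l\kappa \equiv \sum l/r_p \pmod 2$. This proves the second statement, which excludes the four signatures with $\kappa < 1/15$.
\end{proof}

We refer to the second statement as the \emph{parity condition}.

The group $\Gam_p$ acts on the sphere of lines through $p$ as a finite subgroup of $\SO(3)$, with the scalars as kernel. Orthogonal lines are antipodal, and a reflection of order $n$ acts as a rotation of order $n$. Call $p$ \emph{polyhedral} if this subgroup is tetrahedral, octahedral, or icosahedral.

\begin{lem}\label{lem:Local}
Let $p$ lie on a mirror $M$ of order $n \ge 3$.
\begin{enumerate}
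\item If $p$ is not polyhedral, then $\Gam_p$ preserves $\{M, M^\perp\}$. Any further mirror through $p$ has order $2$, and its reflection interchanges $M$ and $M^\perp$.
\item If $p$ is polyhedral, then $n \le 5$ and $r_p$ is even. The group $\Gam_{M,p}$ is the product of the reflections in $M$ and the scalars of order dividing $r_p$, so $c_p \equiv -n$. For $n = 4$ and $n = 5$ there are exactly $6$ and $12$ mirrors of order $n$ through $p$. They are all translates of $M$, and $n \mid r_p$.
\end{enumerate}
\end{lem}

\begin{proof}
A cyclic or dihedral group has at most one axis of order at least $3$, which gives (1). In a polyhedral group the axis of $M$ has order $3$, $4$, or $5$, and this order is divisible by $n$, so it equals $n$. This describes $\Gam_{M,p}$. The group also contains a Klein four-group, and the commutator of lifts of two of its generators is $-1$, so $r_p$ is even. The remaining statements describe the vertices of the octahedron and the icosahedron.
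\end{proof}

We use the following case of Knapp's theorem \cite{Knapp}. Suppose that two rotations of the hyperbolic plane through $2\pi/n$, with centers at distance $\delta > 0$, generate a discrete group, and that $\cosh(\delta/2)\sin(\pi/n) = \cos\phi$ with $0 < \phi < \pi/2$. Then either $\phi = \pi/k$ for an integer $k \ge 3$, or $\phi = 2\pi/n$ with $n \ge 7$ odd. In the first case the group has signature $(2,n,k)$ for $k$ odd and $(n,n,k/2)$ for $k$ even.

\begin{lem}\label{lem:Pair}
Let $R, R' \in \Gam$ be reflections with distinct mirrors $M, M'$ and with multiplier $\zeta = \exp(2\pi i/n)$, where $n \ge 3$ is either $3$ or even. Put $\gamma = \gamma(M,M')$.
\begin{enumerate}
\item If $\gamma < 1$, then $\gamma^2 \in \{0, \frac13, \frac23, \frac{3 \pm \sqrt5}{6}\}$ for $n = 3$, $\gamma^2 \in \{0, \frac12\}$ for $n = 4$, and $\gamma = 0$ for $n \ge 6$. In particular, $\gamma \notin (0, \frac13]$.
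\item If $1 \le \gamma < 1/\sin(\pi/n)$, then $\gamma = \cos(\pi/k)/\sin(\pi/n)$ for an integer $k$ with $\frac1n + \frac1k < \frac12$. Moreover, $\Gam$ contains the reflection in the common perpendicular line of $M$ and $M'$ with multiplier $(-\zeta)^k$ if $k$ is odd and $-(-\zeta)^{k/2}$ if $k$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
If $\gamma < 1$, the mirrors meet, and $\gamma^2 = (1 + \cos\psi)/2$, where $\psi$ is the distance between the corresponding points of the unit sphere. The angles between axes of finite subgroups of $\SO(3)$ give (1).

If $\gamma = 1$, then $R^{-1}R'$ is parabolic, contrary to cocompactness. If $\gamma > 1$, then $R$ and $R'$ act on the common perpendicular as rotations through $2\pi/n$, and Knapp's theorem gives $k$. On the span of the polar vectors, $RR'$ has determinant $\zeta^2$ and trace $2\zeta + (\zeta-1)^2\gamma^2 = -2\zeta\cos(2\pi/k)$. Its eigenvalues there are $-\zeta\exp(\pm 2\pi i/k)$, and it is the identity on the orthogonal complement. The required reflection is $(RR')^k$ or $(RR')^{k/2}$.
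\end{proof}

\begin{lem}\label{lem:Cross}
Let $M$ and $M'$ be mirrors of order $n$ that meet orthogonally at a point $p$, which is a cone point of order $n$ on each. If $n = 3$, they do not both have signature of the form $(2,3,r)$, even with different values of $r$. If $n = 4$, they do not both have signature $(2,4,5)$.
\end{lem}

\begin{proof}
Suppose the signatures are $(2,n,r)$ and $(2,n,r')$. On $M$ there is a cone point of order $2$ at distance $\delta$ from $p$, where $\cosh\delta = \cos(\pi/r)/\sin(\pi/n)$. By \eqref{eq:Polar}, an element of $\Gam_M$ inducing the half-turn about this point carries $M'$ to a mirror with polar vector $\cosh(\delta) v_2 + \sinh(\delta) v_0$. In the same way, a translate of $M$ has polar vector $\cosh(\delta') v_1 + \sinh(\delta') v_0$. These two mirrors have $\gamma = \sinh\delta \sinh\delta'$. For $n = 3$ we have $0 < \sinh^2\delta < \frac13$, and likewise for $\delta'$. For $n = 4$ we have $\gamma = \cos(2\pi/5) < \frac13$. Both contradict Lemma \ref{lem:Pair}(1).
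\end{proof}


\section{Forms of small weight}\label{sec:Forms}

\begin{prop}\label{prop:Forms}
If $\Gam$ is small, then $P_4 = Q_0 = Q_1 = 0$. Up to conjugacy there is at most one small lattice with $P_3 \ne 0$.
\end{prop}

\begin{proof}
Let $f$ be a nonzero form of weight $m$, where either $m \in \{3,4\}$, or $m = 5$ and $f = \mc{I}(\omega)$ for some $\omega \in H^0(S, \Omega \otimes K)^G$. We will show that $m = 3$ and that $\Gam$ is determined. This suffices by Lemma \ref{lem:Inflection}, since a nonzero invariant $1$-form $\omega$ gives the nonzero form $\mc{I}(\omega)^2$ of weight $4$.

Let $D$ be the divisor of $f$. For a component $C$ of $D$, let $a$ be its multiplicity and $d > 0$ the degree of $K$ on $\wt{C}$. Summing over $G$-orbits of components,
\begin{equation}\label{eq:Total}
\sum \frac{a d}{n} = 3me \le \frac{m}{96}.
\end{equation}
If $h$ is a local equation of $C$, the expression $(f/h^a) \otimes (dh)^a$ defines a nonzero $H$-invariant holomorphic section $A$ of $K^{m+a} \otimes K_{\wt{C}}^{-a}$ on $\wt{C}$. Here $dh$ is viewed as a section of $K \otimes K_{\wt{C}}^{-1}$. It is holomorphic, by the adjunction formula, and vanishes over the singular points of $C$. We have
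\begin{equation}\label{eq:A}
a\kappa + \deg A = (m+a)d \le \frac{m(m+a)n}{96a}.
\end{equation}

\begin{clm}\label{clm:Geodesic}
Every component of $D$ is totally geodesic.
\end{clm}

\begin{proof}
Suppose that $C$ is not. Then $n = 1$, so $\kappa + \deg A \le 5/16$ by \eqref{eq:A}, and $g = 0$. The Wronskian $W$ is a nonzero invariant holomorphic section of $K_{\wt{C}}^3 \otimes K^{-1}$, so $\deg W < 3\kappa$.

At a cone point of order $r$, choose a parameter $t$ on which a generator of the stabilizer acts by $\zeta_r = \exp(2\pi i/r)$. Choose ball coordinates centered at the image point so that $z$ and $w$ vanish on this branch to orders $b < c$. The generator is then $\diag(\zeta_r^b, \zeta_r^c)$, and it lifts to an element of $\U(2,1)$ with eigenvalues $1, \zeta_r^b, \zeta_r^c$. We have $\ord W = b + c - 3$, and invariance of $A$ gives
\begin{equation}\label{eq:Congruence}
\ord A + (m+a)(b+c) \equiv a \pmod r.
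\end{equation}

Suppose that there are three cone points. The inclusion of $C$ lifts to a holomorphic map $\varphi$ from the disk to $\B^2$, equivariant for a homomorphism from the triangle group to $\Gam$. We assert that
\begin{equation}\label{eq:Regular}
\text{at most one of the three generators has a repeated eigenvalue.}
\end{equation}
Otherwise two of them, which generate the image, have a common eigenvector $u$. The function $|\langle \varphi, u \rangle|^2/|\langle \varphi, \varphi \rangle|$ then descends to a compact curve. Unless it vanishes identically, its logarithm is subharmonic and not harmonic, which is impossible. So $\varphi$ maps into $u^\perp$, contrary to assumption. Note that a generator of order $2$ always has a repeated eigenvalue.

We first exclude the signatures $(2,3,r)$. Since $\deg W < 1/2$, we have $b + c = 3$ at the point of order $2$. By \eqref{eq:Regular}, $b + c \equiv 0 \pmod 3$ at the point of order $3$. Since $\deg A < 1/3$, the section $A$ vanishes at neither point. Thus \eqref{eq:Congruence} gives $m = 4$ and $3 \mid a$. Then $d \le 1/72$ and $\kappa \le 7d/3 < 1/24$. So $r = 7$, and \eqref{eq:Degree} gives $d \ge 1/42$, a contradiction.

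If $a \ge 2$, then $d \le 5/192$ and $\kappa \le 7d/2 < 1/10$. The signature is $(2,4,5)$, $(2,4,6)$, or $(3,3,4)$, so $d \ge 1/20$ by \eqref{eq:Degree}, again a contradiction. Hence $a = 1$. By \eqref{eq:Congruence}, $A$ vanishes at each cone point whose order is not prime to $m+1$.

If $m = 3$, then $\kappa + \deg A \le 1/8$. There is a cone point of order $2$ or $4$, so $\deg A \ge 1/4$, which is impossible. If $m = 5$, then $\kappa + \deg A \le 5/16$. If the least cone order is $2$ or $3$, then $\deg A \ge 1/3$. If it is $4$, then $\kappa$ and $\deg A$ are both at least $1/4$. If it is larger, then $\kappa \ge 2/5$. So this case is impossible too.

Let $m = 4$, so that $\kappa + \deg A = 5d \le 5/24$. The signature $(2,2,2,3)$ would give $d \ge 1/6$, so there are three cone points. At a point of order $r \le 4$ the section $A$ does not vanish. There $b = 1$ and $5(1+c) \equiv 1 \pmod r$, so the generator has a repeated eigenvalue. By \eqref{eq:Regular}, two of the cone orders are at least $5$. The bound on $\kappa$ leaves $(2,5,r)$ with $5 \le r \le 10$ and $(2,6,r)$ with $6 \le r \le 8$. In the first family, $\kappa \ge 1/10$ and $\deg A \ge 1/5$, which is too large. In the second, $\deg A \le 1/24$, so $A$ has no zeros and $d = \kappa/5$. This is $1/30$, $4/105$, or $1/24$, and only the last is compatible with \eqref{eq:Degree}.

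It remains to exclude $(2,6,8)$. Here $b = 1$ at each cone point. By \eqref{eq:Congruence}, the generators lift to $g_2, g_6, g_8 \in \U(2,1)$ with eigenvalues
\[
(1,-1,1), \qquad (1, \zeta_6, -\zeta_6), \qquad (1, \zeta_8, -1).
\]
Their product in a suitable order is a scalar $\exp(i\theta)$. Taking determinants gives $\theta \in \{-5^\circ, 115^\circ, 235^\circ\}$. Also $\tr(g_2 g_8) = \exp(i\theta)\tr(g_6^{-1}) = \exp(i\theta)$. Let $u$ be the unit positive eigenvector of $g_8$ with eigenvalue $\zeta_8$. Compute this trace in an orthonormal eigenbasis of $g_8$. The diagonal entries of the self-adjoint involution $g_2$ are real, so the imaginary part gives $\langle g_2 u, u \rangle = \sqrt2 \sin\theta$. But $g_8^2$ is a reflection of order $4$ with polar vector $u$. It and its conjugate by $g_2$ therefore have
\[
\gamma \in \{\sqrt2\cos 85^\circ,\ \sqrt2\cos 25^\circ,\ \sqrt2\cos 35^\circ\}.
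\]
Each value contradicts Lemma \ref{lem:Pair}.
\end{proof}

The preimage of $D$ in $\B^2$ is now a union of lines, which we call the lines of $D$. Since $d = 3\kappa/2$, inequality \eqref{eq:Total} becomes
\begin{equation}\label{eq:Budget}
\sum \frac{a\kappa}{n} \le \frac{m}{144}.
\end{equation}
We call $a\kappa/n$ the \emph{cost} of a line. Invariance of $f$ under the reflections in a line gives $a \equiv -m \pmod n$. By Lemma \ref{lem:Parity}, a line of order $1$ would cost at least $1/15 > 5/144$, so all lines of $D$ are mirrors. For a point $p$ on a line $M$ of $D$, let $j_p$ be the sum of the multiplicities of the other lines of $D$ through $p$. Then $\ord_p A = j_p$, so
\begin{equation}\label{eq:Meet}
\frac{(3m+a)\kappa}{2} = \sum_{p \in M/\Gam_M} \frac{j_p}{r_p}.
\end{equation}

\begin{clm}
We have $m \ne 5$.
\end{clm}

\begin{proof}
Suppose $f = \mc{I}(\omega)$. If $\{z = 0\}$ is a mirror of order $n$, invariance shows that $z^{n-2}$ divides $\omega$, so $a \ge 3(n-2)$. The cost is then at least $1/15$ for $n = 3$ and at least $1/28$ for $n \ge 4$. Both exceed $5/144$. Hence every line of $D$ has $n = 2$ and $a$ odd. If $a \ge 3$, the cost is again at least $1/28$. So $a = 1$ and $\kappa \le 5/72$. For the signatures
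\[
(2,3,7), \quad (2,3,8), \quad (2,3,9), \quad (2,3,10), \quad (2,4,5),
\]
the left side of \eqref{eq:Meet} is $\frac{4}{21}, \frac13, \frac49, \frac{8}{15}, \frac25$, respectively.

If $r_p$ is odd, then $M^\perp$ is not a line of $D$, and the reflection in $M$ pairs off the other lines through $p$. So $j_p$ is even. In particular, $j_p = 0$ when $r_p = 3$. Now \eqref{eq:Meet} can hold only if there is a point with $(r_p, j_p) = (9,4)$ or $(5,2)$. An element of order $r_p$ in $\Gam_{M,p}$ permutes the other $j_p$ lines. It acts on the sphere as a rotation about the axis of $M$ whose order divides both $r_p$ and $j_p$, so it is a scalar. Since $f$ vanishes to order $j_p + 1$ at $p$ and has weight $5$, invariance gives $r_p \mid j_p + 11$. This fails in both cases.
\end{proof}

\begin{clm}
We have $m \ne 4$.
\end{clm}

\begin{proof}
Here the total cost is at most $1/36$. If $a \ge n$, the signature is $(2,3,7)$, the order $n$ is even, and $a \le 7n/6$. Thus $a = n \in \{2,4\}$. The left side of \eqref{eq:Meet} is $1/6$ or $4/21$, and neither is a sum of halves, thirds, and sevenths. So $a < n$. A line of order $3$ would cost at least $2/45$, and one of odd order $n \ge 7$ at least $1/35$. Hence every line has $a = n - 4$, where $n = 5$ or $n \ge 6$ is even.

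By Lemma \ref{lem:Local}, a point with $j_p > 0$ is of one of two kinds. Either $j_p = n' - 4$, where $n' \ge 5$ is the order of $M^\perp$ and divides $r_p$, or $n = 5$, $j_p = 11$, and $10 \mid r_p$.

If $n = 5$, then $\kappa \le 5/36$. The parity condition leaves $(2,5,6)$, $(3,3,5)$, and $(2,3,r)$ with $r \equiv 2 \pmod 4$ and $r \le 34$. In the first two cases the left side of \eqref{eq:Meet} is $13/15$, while the right side is at most $\frac15 + \frac26$. In the last case, $j_p = 13(r-6)/12$ at the point of order $r$. So $(r, n') = (18,17)$ or $(30,30)$. The former violates $n' \mid r$. In the latter, the two lines together cost at least $\frac{2}{75} + \frac{26}{30 \cdot 42} > \frac{1}{36}$.

Thus all lines have even order at least $6$, and $\kappa \le 1/12$. Some cone order $r$ is divisible by an even $n' \ge 6$. The signature is therefore $(2,3,8)$, $(2,3,10)$, $(2,3,12)$, or $(2,4,6)$, and \eqref{eq:Meet} reads $n' - 4 = (n+8)\kappa r/2$. The last signature gives no solution. The first three give $n = 16, 10, 8$, with costs $\frac1{32}, \frac1{25}, \frac1{24}$. All exceed $1/36$.
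\end{proof}

\begin{clm}\label{clm:Three}
The lines of $D$ form a single orbit, with $n = 4$, $a = 1$, and signature $(2,3,12)$. They meet only at the cone points of order $12$, and these are octahedral.
\end{clm}

\begin{proof}
Now $m = 3$ and the total cost is at most $1/48$, so $a < n$. This excludes $n = 3$, and a line of odd order $n \ge 5$ would cost at least $2/75$. So all lines have even order, with $a = 1$ for $n = 2$ and $a = n - 3$ otherwise.

If $n = 2$, the signature is $(2,3,7)$ or $(2,3,8)$. The left side of \eqref{eq:Meet} is $5/42$ or $5/24$, and the equation has no solution.

Let $n \ge 6$. By Lemma \ref{lem:Local}, if $j_p > 0$ then $M^\perp$ is a line of $D$, so $r_p$ is even. Again the signature is $(2,3,7)$ or $(2,3,8)$. In the first case the cost forces $n \le 24$, so the left side of \eqref{eq:Meet} is $(n+6)/84 < 1/2$, which is impossible. In the second case $n = 6$ and the cost is $1/48$, so all lines of $D$ are translates of $M$. No cone order is divisible by $6$, so the right side of \eqref{eq:Meet} is zero, again a contradiction.

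Hence all lines have $n = 4$, $a = 1$, and $\kappa \le 1/12$. They meet only where $4 \mid r_p$, with $j_p = 1$ at an orthogonal crossing and $j_p = 5$ at an octahedral point. The solutions of \eqref{eq:Meet} are $(2,4,5)$ with $j_p = 1$ and $(2,3,12)$ with $j_p = 5$. They cost $1/80$ and $1/48$, so there is only one orbit of lines. Lemma \ref{lem:Cross} excludes $(2,4,5)$.
\end{proof}

We finish by recovering $\Gam$ from Claim \ref{clm:Three}. Let $M$ be a line of $D$, and let $p$ and $q$ be the vertices of orders $12$ and $2$ of a triangle in its $(2,3,12)$ tiling. Since $D$ is ample, the Lefschetz theorem says that $D$ is connected and $\pi_1(D) \to \pi_1(S)$ is onto. So the union of the lines of $D$ is connected. The group $\Gam$ acts transitively on the edges of the connected bipartite graph of lines and crossing points. Therefore
\[
\Gam = \langle \Gam_M, \Gam_p \rangle = \langle \Gam_{M,q}, \Gam_p \rangle.
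\]

The distance from $p$ to $q$ is known, so the triple $(M,p,q)$ is unique up to $\PU(2,1)$. Since $A$ does not vanish at $q$, in coordinates centered at $q$ we have
\[
\Gam_{M,q} = \{\diag(\alpha,\beta) : \beta^2 = \alpha^4\beta^3 = 1\}.
\]
Indeed, the left side is contained in the right side and both have order $8$. The group $\Gam_p$ is generated by the scalars of order dividing $12$ and the reflections of order $4$ in six lines. These lines form a regular octahedron in the sphere with one vertex at $M$, so they are unique up to a rotation about $M$. Such a rotation commutes with $\Gam_{M,q}$. Thus $\Gam$ is unique up to conjugacy.
\end{proof}


\section{Mirrors of order three}\label{sec:Tubes}

In this section we prove the following.

\begin{prop}\label{prop:Three}
If $\Gam$ is small, then $\chi(Z) \ge 0$.
\end{prop}

We begin with a volume estimate that allows the mirrors to cross. Let $\mc{M}$ be a $\Gam$-invariant family of mirrors of order $n$. For $p \in M \in \mc{M}$, set $\lambda_p = 0$ if no other member of $\mc{M}$ passes through $p$. Otherwise set $\lambda_p = (1+\gamma)/(1-\gamma)$, where $\gamma$ is the largest value of $\gamma(M,M')$ over the other members $M'$ through $p$.

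\begin{lem}\label{lem:Tube}
Let $t > 0$, and suppose that $\gamma(M,M') \ge 1 + 2t$ for all disjoint $M, M' \in \mc{M}$. Then
\[
\frac{e}{3} \ge \frac1n \sum_{M \in \mc{M}/\Gam} \Big( \big(t + \tfrac12 t^2\big)\kappa(M) - t^2 \sum_{p \in M/\Gam_M} \frac{\lambda_p}{r_p} \Big).
\]
\end{lem}

\begin{proof}
Use the invariant measure with Lebesgue density $\frac{2}{\pi^2}(1 - |x|^2)^{-3}$. This is the square of the Chern form of $K/3$, so $\B^2/\Gam$ has measure $e/3$. Let $T(M)$ be the tube on which $\sinh^2(\mathrm{dist}(x,M)/2) < t$. By hypothesis, disjoint members of $\mc{M}$ have disjoint tubes. For $M = \{z = 0\}$, the tube is $|z|^2 < t(1 - |z|^2 - |w|^2)$. Integrating over $z$ leaves the density $(2t + t^2)\pi^{-1}(1-|w|^2)^{-2}$ on $M$. Hence $T(M)/\Gam_M$ has measure $(t + \frac12 t^2)\kappa/n$.

For $p \in M$, let $E(M,p)$ be the set of $x \in T(M)$ such that some other member of $\mc{M}$ through $p$ is at least as close to $x$ as $M$ is. Suppose that $x$ lies in several tubes, and let $M_0$ be a nearest mirror in $\mc{M}$. Each other $M$ with $x \in T(M)$ meets $M_0$ at a point $p$, and then $x \in E(M,p)$. So the number of tubes containing $x$ is at most one more than the number of sets $E(M,p)$ containing $x$. We integrate this inequality over $\B^2/\Gam$. Since $|\Gam_{M,p}| = n r_p$, it remains to show that $E(M,p)$ has measure at most $t^2\lambda_p$.

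Put $p = 0$ and use the coordinates $X = x/\sqrt{1 - |x|^2}$. The measure becomes a multiple of Lebesgue measure for which the ball $|X|^2 < s$ has measure $s^2$. The tube is $|X|^2 \sin^2\psi < t$, where $\psi$ is the angle between $\C X$ and $M$. On $E(M,p)$, the triangle inequality for angles gives $\psi \ge \theta/2$, where $\cos\theta = \gamma$. As $\sin^2\psi$ is uniformly distributed on $[0,1]$, the measure is at most
\[
\int_{\sin^2(\theta/2)}^1 \frac{t^2}{s^2}\,ds = t^2\cot^2(\theta/2) = t^2\lambda_p. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:Gap}
If $\Gam$ is small, then any two disjoint mirrors of order $3$ satisfy $\gamma \ge 13/12$.
\end{lem}

\begin{proof}
Suppose not. Since $\frac{2}{\sqrt3}\cos(\pi/9) > 1.085 > \frac{13}{12}$, Lemma \ref{lem:Pair}(2) applies with $k = 7$ or $8$. In both cases the common perpendicular is a mirror $M$ whose order $n$ is divisible by $6$. Its Fuchsian group contains the $(2,3,7)$- or $(3,3,4)$-triangle group, so its signature is $(2,3,7)$, $(3,3,4)$, or $(2,3,8)$. No cone order is divisible by $6$, so the translates of $M$ are pairwise disjoint by Lemma \ref{lem:Local}.

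Let $\gamma_0 > 1$ be a lower bound for $\gamma$ on pairs of distinct translates of $M$. Lemma \ref{lem:Tube} gives
\begin{equation}\label{eq:Six}
(\gamma_0 - 1)(\gamma_0 + 3)\,\kappa \le \frac{n}{108}.
\end{equation}
We now apply Lemma \ref{lem:Pair}(2) to such pairs.

If $n = 6$, then $k \ge 4$. The value $k = 4$ gives a reflection of order $6$ in a line orthogonal to $M$, hence a cone order divisible by $6$. So we can take $\gamma_0 = 1.6 < 2\cos(\pi/5)$.

If $n = 12$, the value $k = 3$ gives a reflection of order $4$ in a line orthogonal to $M$. If it occurs, then $\kappa \ge 1/24$ and we take $\gamma_0 = 1.9$. Otherwise $k \ge 4$ and we take $\gamma_0 = 2.7$.

If $n \ge 18$, we take $\gamma_0 = n/2\pi < 1/(2\sin(\pi/n))$. Then $(\gamma_0-1)(\gamma_0+3) > n^2/40 \ge 0.45n$.

Since $\kappa \ge 1/42$, inequality \eqref{eq:Six} fails in every case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Three}]
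Take $t = 1/24$ in Lemma \ref{lem:Tube}. For every invariant family $\mc{M}$ of mirrors of order $3$, we obtain
\begin{equation}\label{eq:F}
\sum_{M \in \mc{M}/\Gam} F(M) \le 4, \qquad F(M) = 49\kappa - 2\sum_p \frac{\lambda_p}{r_p} = 98(g-1) + \sum_p w_p,
\end{equation}
where $w_p = 49 - (49 + 2\lambda_p)/r_p$.

Call a point $p$ on a mirror $M$ of order $3$ \emph{inessential} if $\det(\Gam_p)$ has order $3$ and $\Gam_p$ is transitive on the mirrors of order $3$ through $p$. Otherwise call it \emph{essential}. The set $Z$ is the disjoint union of a finite set and of the curves $M/\Gam_M$ with their essential points removed, one for each orbit of mirrors of order $3$. Assume that $\chi(Z) < 0$. Then some $M$ satisfies
\begin{equation}\label{eq:Bad}
2g + \#\{\text{essential points of } M/\Gam_M\} \ge 3.
\end{equation}
We will contradict \eqref{eq:F}.

\medskip

\emph{Local contributions.} We use Lemma \ref{lem:Local}, writing $r = r_p$. If $p$ is not polyhedral, then $\lambda_p \le 1$, and $\lambda_p = 0$ unless $3 \mid r$. If $p$ is polyhedral, then $r$ is even, and $M^\perp$ is a mirror if and only if $3 \mid r$. When $3 \nmid r$, the point is therefore tetrahedral with four mirrors of order $3$, and $\lambda_p \le 2 + \sqrt3 < 4$. When $3 \mid r$, there are either eight such mirrors and $\lambda_p \le 5 + 2\sqrt6 < 10$, or $p$ is icosahedral, there are twenty, and $\lambda_p < 30$.

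Points with $r = 1$ are inessential. So are polyhedral points with $r = 2$ and icosahedral points with $r = 6$. Indeed, in these two cases $\Gam_p$ is generated by reflections of order $3$ and scalars of order dividing $6$, and the mirrors of order $3$ form one orbit. At any other point with $r = 2$, the group $\Gam_p$ is generated by the reflections in $M$ and one of $\diag(\pm1,-1)$, and the point is inessential if $-1 \in \Gam_p$. So at an essential point with $r = 2$, the reflection of order $2$ in $M^\perp$ lies in $\Gam$, and $c_p = \lambda_p = 0$.

These remarks give Table \ref{tb:w}. The bound $37.5$ holds at every point of order $6$ that is not icosahedral. We also have $w_p \ge 49 - 109/r$ at every point.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
$r$ & $2$ & $3$ & $4$ & $5$ & $6$ & $\ge 7$ \\
\hline
any point & $20.5$ & $32$ & $34.75$ & $39.2$ & $30.8$ & $39.9$ \\
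essential & $24.5$ & $32$ & $34.75$ & $39.2$ & $37.5$ & $39.9$ \\
not polyhedral & $24.5$ & $32$ & $36.75$ & $39.2$ & $40.5$ & $49 - 51/r$ \\
\hline
\end{tabular}
\end{center}
\caption{Lower bounds for $w_p$}\label{tb:w}
\end{table}

Let $\mc{M}$ be the orbit of $M$. When $g = 0$, we contradict \eqref{eq:F} by showing that $\sum w_p > 102$.

\medskip

\emph{Case 1: $M/\Gam_M$ is not a triangle orbifold.} If $g \ge 1$, then $F(M) \ge 20.5$. Let $g = 0$. Five or more cone points give $\sum w_p \ge 102.5$. Four cone points, at least two of which have order at least $3$, give $\sum w_p \ge 102.6$. So far we have not used \eqref{eq:Bad}. For the remaining signatures $(2,2,2,r)$, the parity condition gives $r \equiv 2 \pmod 4$, so $r \ge 6$. At least three cone points are essential, so $\sum w_p \ge \min(73.5 + 30.8,\ 69.5 + 37.5) > 102$.

\medskip

In the other cases there are three cone points, and all are essential.

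\medskip

\emph{Case 2: no cone point has order $2$.} For $(3,3,r)$, parity makes $r$ odd, so $r \ge 5$ and $\sum w_p \ge 103.2$. For $(3,4,4)$, the two points of order $4$ are not both polyhedral, since \eqref{eq:Normal} would read $\frac14 \equiv \frac c3 - \frac32$. So $\sum w_p \ge 103.5$. Every other signature gives $\sum w_p \ge 104.25$.

\medskip

\emph{Case 3: the signature is $(2,q,r)$ with $q \le r$.} Write $w_q$ and $w_r$ for the contributions of the last two points. It suffices to show that $w_q + w_r > 77.5$. We first prove that
\begin{equation}\label{eq:NotPoly}
\text{the point of order $r$ is not polyhedral if } (q,r) \in \{(5,6), (4,12), (3,18)\}.
\end{equation}
Suppose it is, and center coordinates there. Since $3 \mid r$, some mirror of order $3$ through the origin has a polar vector $u$ with $|\langle u, v_2 \rangle|^2 = 1/3$. There is a cone point of order $2$ at distance $\delta$, where $\cosh\delta = \cos(\pi/q)/\sin(\pi/r)$. It is essential, so $\Gam$ contains the reflection $R$ of order $2$ with polar vector \eqref{eq:Polar}. Then
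\[
\langle Ru, u \rangle = 1 - \tfrac23\cosh^2(\delta/2) = \tfrac13(2 - \cosh\delta).
\]
In the three cases $\cosh\delta \approx 1.618, 2.732, 2.879$. So $0 < |\langle Ru, u \rangle| < \frac13$, contrary to Lemma \ref{lem:Pair}(1). This proves \eqref{eq:NotPoly}.

Let $q \ge 5$. If neither $q$ nor $r$ is $6$, then $w_q + w_r \ge 78.4$. If one is $6$, parity makes the other odd. Then $w_q + w_r \ge 37.5 + 41.7$ for $q = 6$, and $w_q + w_r \ge 39.2 + 40.5$ for $(q,r) = (5,6)$, by \eqref{eq:NotPoly}.

Let $q = 4$. Parity gives $r \equiv 4 \pmod 8$. We have $w_r \ge 43.55$ for $r \ge 20$, and $w_r \ge 44.75$ for $r = 12$ by \eqref{eq:NotPoly}. In both cases $w_q + w_r > 78$.

Let $q = 3$. Parity gives $r \equiv 2 \pmod 4$, so $r \ge 10$. Congruence \eqref{eq:Normal} reads
\begin{equation}\label{eq:23r}
\frac14 - \frac{3}{2r} \equiv \frac{c}{3} + \frac{c'}{r} \pmod 1,
\end{equation}
where $c$ and $c'$ belong to the points of orders $3$ and $r$. If the latter were polyhedral, then $c' \equiv -3$ and $\frac14 + \frac{3}{2r} \in \frac13\Z$. This forces $r = 18$, contrary to \eqref{eq:NotPoly}. So that point is not polyhedral. For $r \ge 18$ we get $w_q + w_r > 32 + 46$.

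There remain $r = 10$ and $r = 14$. No other mirror of order $3$ passes through the points of orders $2$ and $r$. By \eqref{eq:23r}, $c \equiv 0 \pmod 3$. So at the point $p$ of order $3$, the group $\Gam_{M,p}$ consists of all $\diag(\alpha,\beta)$ with $\alpha^3 = \beta^3 = 1$. Thus $M' = M^\perp$ is a mirror of order $3$ on which $p$ has cone order $3$. By Lemma \ref{lem:Cross}, its signature is not of the form $(2,3,r')$. In particular, it is not a translate of $M$. Hence $F(M) = 49\kappa$, which is $14/3 > 4$ when $r = 14$.

For $r = 10$, enlarge $\mc{M}$ by adding the orbit of $M'$. Now $F(M) = \frac{49}{15} - \frac23 = 2.6$, and it suffices to show that $F(M') > 1.4$. The mirror $M'$ has a cone point of order $3$, and parity excludes $(2,2,2,3)$. By the first part of Case 1, we may assume that its signature is $(3,q',r')$ with $q', r' \ge 3$. We need $w_{q'} + w_{r'} > 67.4$.

If one of $q', r'$ is $3$, the other is odd and at least $5$, so the sum is at least $71.2$. Otherwise the sum is at least $69.5$, unless one of the two points is icosahedral of order $6$. In that event, parity shows that the other has order congruent to $2$ modulo $4$. It is not also icosahedral of order $6$, since \eqref{eq:Normal} would read $\frac12 \equiv \frac c3 - 1$. So the sum is at least $30.8 + 37.5 = 68.3$.

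In every case \eqref{eq:F} fails. Hence $\chi(Z) \ge 0$.
\end{proof}


\section{The minimal orbifold}\label{sec:End}

\begin{proof}[Proof of Theorem \ref{thm:Vol}]
If $\Gam$ is not cocompact, then $\mathrm{vol}(\B^2/\Gam) \ge 1/4 > \pi^2/108$ by Parker's theorem \cite{Parker}. Suppose that $\Gam$ is cocompact and $e(\B^2/\Gam) \le 1/288$. Propositions \ref{prop:Three}, \ref{prop:Index}, and \ref{prop:Forms} give
\[
0 \le \chi(Z) \le P_3 + P_4 + Q_0 + Q_1 - 1 = P_3 - 1.
\]
So every small lattice has $P_3 \ne 0$. By Proposition \ref{prop:Forms}, any two small lattices are conjugate. Since $\Gam_*$ is small, $\Gam$ is conjugate to $\Gam_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Aut}]
The group $\Aut(S)$ is finite. The lifts of its elements to $\B^2$ form a lattice $\Gam$ with $e(\B^2/\Gam) = e(S)/|\Aut(S)|$. Now apply Theorem \ref{thm:Vol}.
\end{proof}

\begin{rems}\
\begin{enumerate}

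\item Every surface attaining the bound in Theorem \ref{thm:Aut} is arithmetic. Stover's descriptions of the extremal automorphism groups and of the smallest extremal surfaces \cite[\S 5]{Stover} therefore apply to all smooth compact quotients of $\B^2$. In particular, the least Euler characteristic of an extremal surface is $63$.

\item The only facts about $\Gam_*$ used in the proof of Theorem \ref{thm:Vol} are that it is cocompact and has Euler characteristic $1/288$. So the argument also gives a proof of the arithmetic case that does not use the classification of arithmetic lattices.

\item We have not determined the smallest \emph{noncompact} quotient of $\B^2$. Parker \cite{Parker} conjectured that its volume is $\pi^2/27$.

\end{enumerate}
\end{rems}


\end{document}
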